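\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\Prob}[1]{\mathbf{P}\left\{#1\right\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\one}{\mathds{1}}
\newcommand{\diff}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Polynomial Fluctuations in Every Dimension]{Polynomial Fluctuations for Pareto Layers and Passage Times in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


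\begin{abstract}
We bound the concentration function of the optimal value in random optimization problems whose solution crosses many independent blocks and has only polynomially many possible histories. No stabilization, curvature or exact solvability is assumed. The main application is to the number of Pareto layers, or equivalently the length of the longest chain, of a Poisson process of intensity $s$ in $[0,1]^d$. For every $d\ge2$ and large $s$, each of its values has probability at most $s^{-c/d^2}$, where $c>0$ is an absolute constant. The same bound shows that first-passage times over distance $n$ in $\ZZ^d$ fluctuate at least on the scale $n^{c/d}$, in every dimension, in every direction and for every continuous weight distribution. The same holds for last-passage times. As far as we know, the best earlier lower bound for passage times in dimensions $d\ge3$ was a constant.
\end{abstract}

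\maketitle

\section{Introduction}

Let $d\ge2$, and for $s>0$ let $\sP_s$ be a homogeneous Poisson process of intensity $s$ in the unit cube of $\R^d$. Write $x\prec y$ if every coordinate of $x$ is smaller than the corresponding coordinate of $y$. The minimal points of $\sP_s$ form its first \emph{Pareto layer}. The minimal points of what remains form the second layer, and so on. A point belongs to the $k$-th layer exactly when the longest chain ending at it has $k$ points, so the number of layers is
\begin{equation}
\label{eq:Ls}
L_s=L(\sP_s):=\max\{k:\ x_1\prec\dots\prec x_k\text{ for some }x_1,\dots,x_k\in\sP_s\}.
\end{equation}
This paper concerns the size of the fluctuations of $L_s$ and of similar optimal values.

The first layer is well understood. Its cardinality has variance of order $\log^{d-1}s$ and is asymptotically normal \cite{BDHT05}. Bhattacharjee and Molchanov \cite{BM22} found the optimal rate of convergence by extending the stabilization bounds of \cite{LSY19,LPS16} from balls to general regions, which may be long and thin. Growing dimensions are studied in \cite{BIJM26}. These results rely on the fact that the minimality of a point is decided inside a region of small expected content. The layering as a whole behaves differently, since one additional point can displace the longest chain over most of its length.

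For $L_s$ there is a law of large numbers of order $s^{1/d}$ \cite{BW88}, and the layers have a deterministic limit shape \cite{CEH14}. The fluctuations of $L_s$ are at most of order $s^{1/(2d)}$, see \cite{BB92,BLM00}. When $d=2$, a polynomial lower bound was proved by Bollob\'as and Janson \cite{BJ97}, and Baik, Deift and Johansson \cite{BDJ99} identified the order $s^{1/6}$ and the Tracy--Widom limit. We know of no polynomial lower bound for any $d\ge3$, and of no proof that the variance diverges in every dimension.

The same gap is a long-standing problem in first-passage percolation on $\ZZ^d$, see \cite[Ch.~3]{ADH17}. In the plane, the variance of the passage time over distance $n$ is at least of order $\log n$ \cite{NP95,PP94}. For $d\ge3$, the available lower bound is a positive constant \cite{Kes93}. The planar proofs perturb the environment in a deterministic region that the optimal path must cross, and in higher dimensions such regions are too large. Even the expected answer has been disputed. It has been argued in the physics literature that the Kardar--Parisi--Zhang class has a finite upper critical dimension, above which the fluctuation exponent vanishes \cite{LK97}, while simulations such as \cite{MPPR02} point the other way.

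We prove that the fluctuations are polynomially large in every dimension, for the number of Pareto layers and for first- and last-passage times. In particular, the fluctuation exponents of these models do not vanish in any finite dimension. The three results come from one abstract inequality, which uses two properties of optimal paths. First, an optimal path stays optimal when the environment is improved along it. In fact, such an improvement can only shrink the family of optimal paths, much as an added point can only shrink a stabilization region in \cite{BM22}. Second, an initial piece of the optimal path is determined by its endpoint and the environment behind it, and there are only polynomially many endpoints.

We measure fluctuations by the concentration function
\begin{displaymath}
Q(X):=\sup_{a\in\R}\Prob{a\le X<a+1}.
\end{displaymath}
For integer-valued $X$, this is the mass of the largest atom. Every interval of length $u$ has probability at most $(u+1)Q(X)$. Hence Chebyshev's inequality gives
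\begin{equation}
\label{eq:QVar}
\big(4\sqrt{\Var X}+1\big)\,Q(X)\ge 3/4,
\end{equation}
where $\Var X:=\infty$ if $X$ is not square integrable.

The idea of the proof is as follows. An atom of the optimal value yields a bounded function of the environment which increases, at a definite average rate, under improvements along the optimal path. Suitable conditional weights of the initial pieces of the path then increase at a comparable rate. The logarithms of these weights lie in a range of logarithmic size, and there are logarithmically many length scales. So, on most scales, the maxima of the weights over two nearby stretches of the path are comparable. Whenever they are, their ratio can be used to build a new function whose rate of increase is larger by a constant factor. The gains on different scales multiply, while the final rate cannot exceed the probabilistic cost of one improvement. The initial atom must therefore be polynomially small.

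Several ingredients have precedents. Bounding atoms through monotone changes of the input goes back to Erd\H{o}s \cite{Erd45}, and resampling near a geodesic is a standard tool since \cite{BK93}. Comparing two maxima through the growth of their joint maximum is the device of Dekking and Host \cite{DH91}. Our heuristic guide was the effect of a population cutoff on a travelling front, found by Brunet and Derrida \cite{BD97}. A related squared logarithm occurs in the trade-off between accuracy and privacy for partial sums \cite{DNPR10}. The step that makes the gains multiply, Theorem~\ref{thm:amp}, appears to be new.

\section{Notation and main results}
\label{sec:main}

Let $J\in\N$ and $N:=4^J$. Let $\Omega:=\Omega_1\times\dots\times\Omega_N$ be a product of Borel spaces with a product probability measure $\P$. The coordinates of $\omega=(\omega_1,\dots,\omega_N)$ are called \emph{blocks}. We are given a measurable function $L:\Omega\to\R$ and measurable maps $Y_1,\dots,Y_N$ from $\Omega$ to a Borel space, called \emph{labels}. In applications, $Y_t$ records where an optimal path leaves the $t$-th block, so it depends on all blocks. We call $(Y_1,\dots,Y_t)$ the \emph{history} at time $t$, and write $\omega\sim_t\tilde\omega$ if
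\begin{displaymath}
\omega_u=\tilde\omega_u\quad\text{and}\quad Y_u(\omega)=Y_u(\tilde\omega)\qquad\text{for all }u\le t.
\end{displaymath}
Fix $H\ge N$ and $K\ge1$. The following conditions are imposed for every $t\in\{1,\dots,N\}$.

\begin{enumerate}
\item[(A1)] \textit{Number of histories:} There is a measurable function $n_t:\Omega_1\times\dots\times\Omega_t\to\N$ with $\E n_t\le H$ such that, when $\omega_1,\dots,\omega_t$ are fixed, the history at time $t$ takes at most $n_t(\omega_1,\dots,\omega_t)$ values.

\item[(A2)] \textit{Improvements:} There is a relation $\to_t$ on $\Omega$ such that, whenever $\omega\to_t\omega'$,
\begin{enumerate}
\item[(A2.1)] $\omega$ and $\omega'$ differ only in block $t$, all $N$ of their labels agree, and $L(\omega')\ge L(\omega)+1$;
\item[(A2.2)] every $\tilde\omega$ with $\tilde\omega\sim_t\omega$ satisfies $\tilde\omega\to_t\tilde\omega'$, where $\tilde\omega'$ is obtained from $\tilde\omega$ by replacing block $t$ with $\omega'_t$.
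\end{enumerate}
\end{enumerate}

Thus an improvement in block $t$ can be recognized from the first $t$ blocks and the history. The last condition says that improvements are usually available and do not distort the law too much.

\begin{enumerate}
\item[(A3)] \textit{Cost of an improvement:} There are an event $G_t$ with $\P(G_t^c)\le1/N$ and a probability kernel $\kappa_t$ from $G_t$ to $\Omega$ such that $\kappa_t(\omega,\cdot)$ is concentrated on $\{\omega':\omega\to_t\omega'\}$ for all $\omega\in G_t$, and
\begin{displaymath}
\int_{G_t}\kappa_t(\omega,A)\,\P(\diff\omega)\le K\,\P(A)\quad\text{for all measurable }A\subseteq\Omega.
\end{displaymath}
\end{enumerate}

\begin{theorem}
\label{thm:abstract}
If (A1), (A2) and (A3) hold, then
\begin{displaymath}
Q(L)\le 4\sqrt K\,\exp\left\{-\frac{\log^2N}{2\cdot10^5\,\log H}\right\}.
\end{displaymath}
\end{theorem}

If $H$ is a power of $N$ and $K=N^{o(1)}$, the bound is a negative power of $N$. Some restriction on the number of histories is needed. On a regular tree this number grows exponentially, and the centred maximum of a branching random walk with bounded steps is tight \cite{DH91}.

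Our first application is to Pareto layers. From now on $c_0:=10^{-7}$. We have not tried to optimize this constant.

\begin{theorem}
\label{thm:Pareto}
Let $d\ge2$ and let $L_s$ be given by \eqref{eq:Ls}. For all $s$ larger than a constant depending only on $d$,
\begin{displaymath}
\max_{k}\Prob{L_s=k}\le s^{-c_0/d^2}\qquad\text{and}\qquad\Var L_s\ge s^{2c_0/d^2}.
\end{displaymath}
If $d\ge3$, the same bounds, with $n$ in place of $s$, hold for the number of Pareto layers of $n$ independent uniform points in $[0,1]^d$.
\end{theorem}

Next we consider the lattice $\ZZ^d$, $d\ge2$. Give its nearest-neighbour edges independent weights with a common law $\nu$ on $[0,\infty)$. The \emph{first-passage time} $T(x)$ is the infimum of the total weights of paths from $0$ to $x$. In the directed model, the vertices carry independent weights with a common law $\nu$ on $\R$. For $x\in\ZZ_+^d$, the \emph{last-passage time} $\vec T(x)$ is the largest total weight of a path from $0$ to $x$ in which every step increases one coordinate by one. Let $r_-$ and $r_+$ be the infimum and the supremum of the support of $\nu$, with the convention $\nu(\{\infty\})=0$. Denote by $p_c$ and $\vec p_c$ the critical probabilities of bond percolation and of oriented site percolation on $\ZZ^d$, respectively, and by $\|\cdot\|$ the maximum norm.

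\begin{theorem}
\label{thm:passage}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] If $\nu(\{r_-\})<p_c$, then for all $x\in\ZZ^d$ with $\|x\|$ larger than a constant depending only on $d$ and $\nu$,
\begin{displaymath}
Q(T(x))\le\|x\|^{-c_0/d}\qquad\text{and}\qquad\Var T(x)\ge\|x\|^{2c_0/d}.
\end{displaymath}
\item[(b)] If $\nu(\{r_+\})<\vec p_c$, the same conclusion holds for $\vec T(x)$, $x\in\ZZ_+^d$.
\end{enumerate}
\end{theorem}

Both parts cover all continuous laws, and neither needs a moment assumption. The condition on the extreme atom cannot simply be dropped: if the best possible weights percolate in the oriented sense, the variance can stay bounded in a cone of directions \cite{Zha08}. For $r_-=0$, the condition in (a) is that of Newman and Piza \cite{NP95}. For $r_->0$ it is more restrictive than theirs, which uses the oriented threshold.

Theorem~\ref{thm:passage} also improves the general planar bounds known to us. In an arbitrary prescribed direction, these give fluctuations of order $\sqrt{\log\|x\|}$, see \cite{BC20,Cha19,DHHX20,NP95,PP94}. Powers of $\|x\|$ were obtained in directions where the limit shape is curved \cite{NP95} and in exactly solvable models \cite{Joh00}. Our exponents are far smaller than the ones in those special cases. We do not determine the true order of the fluctuations or their limit law.

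Section~\ref{sec:Pareto} derives Theorem~\ref{thm:Pareto} from Theorem~\ref{thm:abstract}, and Section~\ref{sec:lattice} does the same for Theorem~\ref{thm:passage}. Theorem~\ref{thm:abstract} is proved in Section~\ref{sec:proof}, which can be read independently of these two sections. The Appendix transfers a known concentration inequality to the Poisson setting.

\section{Number of Pareto layers in the hypercube}
\label{sec:Pareto}

We identify configurations with finite subsets $\omega$ of $(0,1)^d$, and write $L(\omega)$ for the largest cardinality of a chain in $\omega$. For $x\prec y$, let $(x,y):=\{z:x\prec z\prec y\}$. The product of the coordinates of $x$ is denoted by $|x|$. Throughout this section $s$ is large, and $c,C$ are positive constants depending only on $d$.

Put $m(v):=\E L_v$ for $v>0$, and $\lambda:=s^{1/d}$. The function $m$ is non-decreasing. We use the standard estimates
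\begin{gather}
\label{eq:mean}
c\lambda\le m(s)\le C\lambda,\\
\label{eq:conc}
\Prob{|L_v-m(v)|>\lambda^{2/3}}\le2\exp\{-c\lambda^{1/3}\},\qquad 0<v\le s,
\end{gather}
which are justified in the Appendix.

Let $N$ be the largest power of $4$ not exceeding $\lambda^{1/4}$, and let $\ell:=m(s)/(2N)$. By \eqref{eq:mean}, $\ell$ is of order $\lambda^{3/4}$. Divide the cube into the shells
\begin{displaymath}
S_i:=\{x\in(0,1)^d:\ (i-1)\ell\le m(s|x|)<i\ell\},\qquad i=1,\dots,2N,
\end{displaymath}
where the upper restriction is omitted for $i=2N$. The index of the shell is non-decreasing along every chain. The $t$-th block of $\omega$ is $\omega\cap(S_{2t-1}\cup S_{2t})$. The blocks of $\sP_s$ are independent. We shall insert points in the odd shells and read the labels in the even ones.

For a chain $\gamma$, let $y_t(\gamma)$ be its largest point in $S_2\cup S_4\cup\dots\cup S_{2t}$, with $y_t(\gamma):=0$ if there is no such point. Fix a Borel total order on $[0,1]^d$. Define $(Y_1(\omega),\dots,Y_N(\omega))$ as the lexicographically smallest of the sequences $(y_1(\gamma),\dots,y_N(\gamma))$, where $\gamma$ runs through the longest chains of $\omega$. A longest chain attaining this minimum is called \emph{selected}.

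Write $\omega\to_t\omega\cup\{x\}$ if some selected chain of $\omega$ meets $S_{2t}$ and has two consecutive points $z,z'\in S_{2t-1}$ with $x\in(z,z')$. Denote by $V_t(\omega)$ the set of all such $x$. It is contained in $S_{2t-1}$, and it is disjoint from $\omega$ because a longest chain cannot be extended.

\begin{lemma}
\label{lem:A12}
Conditions (A1) and (A2) hold with $H=s+1$.
\end{lemma}

\begin{proof}
Let $\omega$ and $\tilde\omega$ have the same first $t$ blocks, and assume that $Y_t(\omega)=Y_t(\tilde\omega)=:y$. We claim that their histories at time $t$ agree. If $y=0$, both histories consist of zeros. Otherwise, take any selected chains $\gamma$ of $\omega$ and $\tilde\gamma$ of $\tilde\omega$. Both contain $y$, and their parts below $y$ lie in the first $t$ blocks. Exchanging these parts gives a chain in $\omega$ and a chain in $\tilde\omega$ with $L(\omega)+L(\tilde\omega)$ points in total. So both new chains are longest. The exchange swaps the first $t$ entries of the sequences $(y_u(\gamma))_u$ and $(y_u(\tilde\gamma))_u$ and leaves the other entries unchanged. By minimality, each of the two histories is lexicographically at most the other, which proves the claim. The argument also shows that the two new chains are selected.

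The label $Y_t$ is either $0$ or a point in the first $t$ blocks. Hence (A1) holds with $n_t$ equal to one plus the number of points in these blocks.

Now let $\omega\to_t\omega':=\omega\cup\{x\}$, with a selected chain $\gamma$ and points $z,z'$ as in the definition. Then $\gamma\cup\{x\}$ is a chain, so $L(\omega')=L(\omega)+1$. Consequently, every longest chain of $\omega'$ consists of $x$ and a longest chain of $\omega$. As $x$ lies in an odd shell, it does not affect any $y_u$. The label sequences of the longest chains of $\omega'$ thus form a subset of those of $\omega$, and this subset contains the sequence of $\gamma$. The minimum is unchanged, and (A2.1) follows.

Finally, let $\tilde\omega\sim_t\omega$. Since $\gamma$ meets $S_{2t}$, the points $z$ and $z'$ lie below $Y_t(\omega)\in S_{2t}$. The above exchange produces a selected chain of $\tilde\omega$ that contains $Y_t(\omega)$ and has $z,z'$ as consecutive points. This proves (A2.2).
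\end{proof}

Put $\eta:=\log^{-d}s$ and $k:=\lceil3\log s\rceil$. Let $G$ be the set of all configurations $\omega$ with the following two properties.
\begin{enumerate}
\item[(i)] $|L(\omega)-m(s)|\le\lambda^{2/3}$, and $|L(\omega\cap(0,x))-m(s|x|)|\le\lambda^{2/3}$ for all $x\in\omega$.
\item[(ii)] There is no chain $x_0\prec\dots\prec x_k$ in $\omega$ with $s|x_i-x_{i-1}|\le\eta$ for all $i=1,\dots,k$.
\end{enumerate}

\begin{lemma}
\label{lem:G}
For large $s$, we have $\Prob{\sP_s\notin G}\le1/N$. If $\omega\in G$, then every longest chain of $\omega$ has between $\ell/2$ and $2\ell$ points in each shell, and
\begin{equation}
\label{eq:vol}
s\Vol(V_t(\omega))\ge\frac{\eta\ell}{4k},\qquad t=1,\dots,N.
\end{equation}
\end{lemma}

\begin{proof}
Rescaling the coordinates shows that $L(\sP_s\cap(0,x))$ has the law of $L_{s|x|}$. By \eqref{eq:conc} and the Mecke formula \cite[Th.~4.1]{LP18}, property (i) fails with probability at most $2(s+1)\exp\{-c\lambda^{1/3}\}$. Next, for large $s$,
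\begin{displaymath}
s\Vol\{y\in(0,1)^d:s|y|\le\eta\}=\eta\sum_{i=0}^{d-1}\frac{\log^i(s/\eta)}{i!}\le e^{-1}.
\end{displaymath}
By the multivariate Mecke formula \cite[Th.~4.4]{LP18}, the expected number of chains violating (ii) is at most $se^{-k}\le s^{-2}$. This proves the first assertion.

Let $\omega\in G$ and let $x_0\prec\dots\prec x_{L(\omega)-1}$ be a longest chain. Then $L(\omega\cap(0,x_j))=j$, so (i) gives $|m(s|x_j|)-j|\le\lambda^{2/3}$. Also, $|L(\omega)-2N\ell|\le\lambda^{2/3}$. The number of points of the chain in any shell therefore differs from $\ell$ by at most $2\lambda^{2/3}+1=o(\ell)$.

In particular, a selected chain meets $S_{2t}$ and has at least $\ell/2$ consecutive points in $S_{2t-1}$. The open boxes between successive ones are disjoint subsets of $V_t(\omega)$. By (ii), any $k$ successive boxes include one of volume at least $\eta/s$. Since $\lfloor(\ell/2-1)/k\rfloor\ge\ell/(4k)$, we obtain \eqref{eq:vol}.
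\end{proof}

\begin{lemma}
\label{lem:A3}
For large $s$, condition (A3) holds with $K=12k/\eta$.
\end{lemma}

\begin{proof}
Take $G_t:=G$, and let $\kappa_t(\omega,\cdot)$ be the law of $\omega\cup\{x\}$ with $x$ uniform in $V_t(\omega)$. Put
\begin{displaymath}
U(\omega):=\big\{x\in\omega:\ \omega\setminus\{x\}\in G,\ x\in V_t(\omega\setminus\{x\})\big\}.
\end{displaymath}
By \eqref{eq:vol} and the Mecke formula,
\begin{align*}
\E\big[\one_G(\sP_s)\kappa_t(\sP_s,A)\big]
&\le\frac{4k}{\eta\ell}\,\E\bigg[\one_G(\sP_s)\,s\int_{V_t(\sP_s)}\one_A(\sP_s\cup\{x\})\,\diff x\bigg]\\
&=\frac{4k}{\eta\ell}\,\E\big[\one_A(\sP_s)\,\#U(\sP_s)\big].
\end{align*}
Each point of $U(\omega)$ lies in $S_{2t-1}$ and belongs to every longest chain of $\omega$. If $U(\omega)$ contains a point $x$, then removing $x$ from a longest chain of $\omega$ leaves a longest chain of $\omega\setminus\{x\}\in G$. By Lemma~\ref{lem:G}, it follows that $\#U(\omega)\le2\ell+1\le3\ell$.
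\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pareto}]
By Lemmas~\ref{lem:A12} and~\ref{lem:A3}, Theorem~\ref{thm:abstract} applies with $\log N=(4d)^{-1}\log s+O(1)$, $H=s+1$ and $K=O(\log^{d+1}s)$. Since $1/(32\cdot10^5)>3c_0$, it gives
\begin{equation}
\label{eq:QLs}
Q(L_s)\le s^{-3c_0/d^2}
\end{equation}
for large $s$. The variance bound follows from \eqref{eq:QVar}.

Now let $d\ge3$, and let $L'_j$ be the length of the longest chain among the first $j$ points of an independent uniform sequence. If $L'_j\ne L'_{j-1}$, then the $j$-th point lies on every longest chain of the first $j$ points. At most $L'_j$ points have this property. By exchangeability and \eqref{eq:binmean},
\begin{displaymath}
\Prob{L'_j\ne L'_{j-1}}\le\E L'_j/j\le Cj^{1/d-1}.
\end{displaymath}
Let $\xi$ be an independent Poisson variable with mean $n$. Then $L'_\xi$ has the law of $L_n$, and
\begin{displaymath}
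\Prob{L'_\xi\ne L'_n}\le\Prob{\xi<n/2}+Cn^{1/d-1}\E|\xi-n|\le Cn^{-1/6}.
\end{displaymath}
Thus $Q(L'_n)\le Q(L_n)+Cn^{-1/6}$, and we conclude by \eqref{eq:QLs} and \eqref{eq:QVar}.
\end{proof}

\section{First- and last-passage times on the lattice}
\label{sec:lattice}

This section contains the proof of Theorem~\ref{thm:passage}. The only outside input is the exponential decay of connectivities below the critical point \cite{AB87,Men86}: in subcritical bond percolation, and in subcritical oriented site percolation, the probability that an open path joins a given vertex to a vertex at distance $k\ge1$ is at most $e^{-ck}$. Here $c>0$ depends on $d$ and on the density.

\begin{proof}[Proof of Theorem~\ref{thm:passage}(a)]
Choose $\delta>0$ with $\nu([r_-,r_-+2\delta))<p_c$. Call an edge \emph{heavy} if its weight is at least $r_-+2\delta$. Note that $p:=\nu([r_-,r_-+\delta])>0$. Put $n:=\|x\|$ and $\ell:=\lceil\log^2n\rceil$, and let $N$ be the largest power of $4$ with $N\ell\le n$.

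Fix an integer $R\ge n$. Let $T_R$ be the passage time from $0$ to $x$ when only paths in $[-R,R]^d$ are allowed, and put $L:=-T_R/\delta$. Let $\Lambda_t:=[-t\ell,t\ell]^d$. For $t<N$, the $t$-th block consists of the weights of the edges contained in $\Lambda_t$ but not in $\Lambda_{t-1}$. All remaining edges of $[-R,R]^d$ belong to block $N$.

To break ties, number the edges by distinct positive integers $i(e)$. Compare paths first by their weight and then by the sum of $2^{i(e)}$ over their edges. Between any two vertices there is then a unique best path in $[-R,R]^d$. It is self-avoiding, and each of its subpaths is the best path between its endpoints. Let $\gamma$ be the best path from $0$ to $x$. Let $Y_t$ be its first vertex of norm $t\ell$, and let $\gamma_t$ be its part from $0$ to $Y_t$.

The path $\gamma_t$ is the best path from $0$ to $Y_t$ inside $\Lambda_t$. So it is determined by $Y_t$ and the first $t$ blocks, and in turn it determines $Y_1,\dots,Y_t$. Hence (A1) holds with $H=(2n+1)^d$.

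Write $\omega\to_t\omega'$ if $\omega'$ is obtained by lowering, by at least $\delta$, the weight of one edge of $\gamma_t$ that belongs to block $t$. No self-avoiding path gains more from this change than $\gamma$ does. Thus $\gamma$ remains the best path, which gives (A2.1). If $\tilde\omega\sim_t\omega$, then $\tilde\omega$ has the same path $\gamma_t$ as $\omega$, which gives (A2.2).

Let $G$ be the event that every path in $[-R,R]^d$ from a vertex $z\in[-n,n]^d$ to a vertex at distance $\ell-1$ from $z$ contains a heavy edge. For large $n$, uniformly in $R$,
\begin{displaymath}
\P(G^c)\le(2n+1)^de^{-c(\ell-1)}\le1/N.
\end{displaymath}
Follow $\gamma_t$ backwards from $Y_t$ until it first reaches distance $\ell-1$ from $Y_t$. All vertices of this piece lie in $\Lambda_t\setminus\Lambda_{t-1}$, so its edges belong to block $t$. On $G$, one of them is heavy. Let $\kappa_t$ replace the weight of the first such edge by an independent sample from $\nu$ conditioned on $[r_-,r_-+\delta]$. This is an improvement, so it does not change $Y_t$.

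Denote by $\omega^{e,v}$ the configuration $\omega$ with the weight of $e$ set to $v$, and by $E(y)$ the set of edges contained in $y+[-\ell,\ell]^d$. For fixed $e$, the image of $\P\otimes\nu$ under $(\omega,v)\mapsto\omega^{e,v}$ is $\P$. Therefore
\begin{align}
\int_G\kappa_t(\omega,A)\,\P(\diff\omega)
&\le\frac1p\sum_e\iint\one\big\{\omega^{e,v}\in A,\ e\in E(Y_t(\omega^{e,v}))\big\}\,\nu(\diff v)\,\P(\diff\omega)\notag\\
&\le\frac{d(2\ell+1)^d}{p}\,\P(A).
\label{eq:resample}
\end{align}
Thus (A3) holds with $G_t=G$ and $K=O(\log^{2d}n)$.

Since $\log^2N/\log H=(1+o(1))d^{-1}\log n$, Theorem~\ref{thm:abstract} yields $Q(L)\le n^{-3c_0/d}$ for large $n$, uniformly in $R$. As $R\to\infty$, the times $T_R$ decrease to $T(x)$. By Fatou's lemma, for every $a\in\R$,
\begin{displaymath}
\Prob{|T(x)-a|<1}\le\liminf_{R\to\infty}\Prob{|T_R-a|<1}\le(2/\delta+1)\,n^{-3c_0/d}.
\end{displaymath}
Together with \eqref{eq:QVar}, this proves both bounds.
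\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:passage}(b)]
Choose $a\in\R$ and $\delta>0$ such that $\nu((a,\infty))<\vec p_c$ and $p:=\nu([a+\delta,\infty))>0$. Call the sum of the coordinates of a vertex its \emph{level}. Let $n$ be the level of $x$, and define $\ell$ and $N$ as in part (a). The $t$-th block consists of the weights of the vertices of the box $[0,x]$ with levels in $((t-1)\ell,t\ell]$. The origin is added to the first block, and the vertices of level above $N\ell$ to the last one. Put $L:=\vec T(x)/\delta$. Break ties as in part (a), using a numbering of the vertices, and let $Y_t$ be the vertex of level $t\ell$ on the best path.

The part of this path up to $Y_t$ is determined by $Y_t$ and the first $t$ blocks. So (A1) holds with $H=(n+1)^d$. An improvement in block $t$ raises, by at least $\delta$, the weight of one vertex of this part that belongs to block $t$. The best path does not change, and (A2) follows as before.

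Let $G$ be the event that every directed path of $\ell$ vertices in $[0,x]$ has a vertex of weight at most $a$. Exponential decay gives $\P(G^c)\le1/N$ for large $n$. On $G$, the best path has such a vertex at a level in $((t-1)\ell,t\ell]$. Let $\kappa_t$ resample the weight of the first one from $\nu$ conditioned on $[a+\delta,\infty)$. This vertex is within distance $\ell$ of $Y_t$, so the computation in \eqref{eq:resample} gives (A3) with $K=(2\ell+1)^d/p$. Theorem~\ref{thm:abstract} now yields $Q(L)\le n^{-3c_0/d}$ for large $n$. As $n\ge\|x\|$, the assertion follows with the help of \eqref{eq:QVar}.
\end{proof}

\section{An amplification inequality and proof of Theorem~\ref{thm:abstract}}
\label{sec:proof}

We return to the setting of Section~\ref{sec:main} and assume (A1) and (A2). Condition (A3) enters only at the end.

Let $\sG_t$ be the $\sigma$-algebra generated by $\omega_1,\dots,\omega_t$ and $Y_1,\dots,Y_t$, and let $\E_t$ denote conditional expectation given $\sG_t$. These $\sigma$-algebras increase with $t$, and $\sG_N$ contains all events. For $\omega,\zeta\in\Omega$, put $\omega*_t\zeta:=(\omega_1,\dots,\omega_t,\zeta_{t+1},\dots,\zeta_N)$. For a bounded measurable $F:\Omega\to[0,\infty)$ and every $\omega\in\Omega$, define
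\begin{equation}
\label{eq:W}
W_tF(\omega):=\int_\Omega F(\omega*_t\zeta)\,\one\{\omega*_t\zeta\sim_t\omega\}\,\P(\diff\zeta),\qquad\mu_t:=W_t1.
\end{equation}
Thus $\mu_t$ is the probability that the history at time $t$ survives a resampling of the later blocks.

Let $I\subseteq\{1,\dots,N\}$ be a non-empty interval. Let $F,\Theta:\Omega\to[0,\infty)$ be bounded and measurable, with $\inf F>0$. We call the triple $(I,F,\Theta)$ \emph{admissible} if
\begin{equation}
\label{eq:adm}
F(\omega')\ge F(\omega)+\Theta(\omega)\qquad\text{whenever }\omega\to_u\omega'\text{ for some }u\in I.
\end{equation}
Fix $b\ge4$ and set $\beta:=1/(100b^2)$. With $r:=\max I$, define
\begin{equation}
\label{eq:Psi}
\Psi(I,F,\Theta):=\E\Big[\sqrt{\E_rF\;\E_r\Theta}\;\Big(\max_{t\in I}W_tF\Big)^{-\beta}\Big].
\end{equation}
Lemma~\ref{lem:cond} below shows that this quantity is finite. The key result is that it grows by a fixed factor, on average, when $I$ is divided into four parts.

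\begin{theorem}
\label{thm:amp}
Let $(I,F,\Theta)$ be admissible, and let $I$ be partitioned into four non-empty intervals $I_1,I_2,I_3,I_4$, listed from left to right. Then there are admissible triples $(I_i,F_i,\Theta_i)$, $i=1,\dots,4$, such that
\begin{equation}
\label{eq:size}
\frac14\sum_{i=1}^4F_i=F,\qquad F_i+\Theta_i\le\frac32(F+\Theta),
\end{equation}
and
\begin{equation}
\label{eq:amp}
\frac14\sum_{i=1}^4\Psi(I_i,F_i,\Theta_i)\ge e^{1/(1600b)}\,\Psi(I,F,\Theta).
\end{equation}
\end{theorem}

We begin with two properties of the operators $W_t$.

\begin{lemma}
\label{lem:cond}
The function $W_tF$ is $\sG_t$-measurable. Almost surely, $\mu_t>0$ and $W_tF=\mu_t\E_tF$. Moreover, $\E\mu_t^{-1}\le H$.
\end{lemma}

\begin{proof}
By Fubini's theorem, \eqref{eq:W} is a measurable function of the first $t$ blocks and the history. Fix these blocks, and let $p_1,\dots,p_k$ be the non-zero conditional probabilities of the possible histories. By (A1), $k\le n_t$. When the $j$-th history occurs, $\mu_t=p_j$, and $W_tF/p_j$ is the conditional mean of $F$ given that history. Finally, the conditional mean of $\mu_t^{-1}$ given the blocks equals $\sum_jp_jp_j^{-1}=k$.
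\end{proof}

\begin{lemma}
\label{lem:mono}
Let $(I,F,\Theta)$ be admissible, and let $\omega\to_u\omega'$ with $u\in I$. Then
\begin{align*}
W_tF(\omega')&=W_tF(\omega)&&\text{if }t<u,\\
W_tF(\omega')&\ge W_tF(\omega)+W_t\Theta(\omega)&&\text{if }t\ge u.
\end{align*}
\end{lemma}

\begin{proof}
If $t<u$, then $\omega'\sim_t\omega$ by (A2.1), and the equality follows. Let $t\ge u$, and take any $\zeta$ with $\omega*_t\zeta\sim_t\omega$. In particular $\omega*_t\zeta\sim_u\omega$, so (A2.2) gives $\omega*_t\zeta\to_u\omega'*_t\zeta$. Since improvements preserve labels, the four configurations $\omega'*_t\zeta$, $\omega*_t\zeta$, $\omega$ and $\omega'$ have the same history at time $t$. Hence $\omega'*_t\zeta\sim_t\omega'$. By \eqref{eq:adm}, we also have $F(\omega'*_t\zeta)\ge(F+\Theta)(\omega*_t\zeta)$. Integrating over all such $\zeta$ proves the inequality.
\end{proof}

We now construct the triples in Theorem~\ref{thm:amp}. For every $\omega$, define
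\begin{displaymath}
M_i:=\max_{t\in I_i}W_tF,\qquad Z:=\log\frac{M_3}{M_1},\qquad\pi_t:=\frac{W_t\Theta}{W_tF},\qquad\pi_*:=\min_{t\in I_3}\pi_t.
\end{displaymath}
Here $Z:=-\infty$ if $M_1M_3=0$, and $\pi_t:=0$ if $\mu_t=0$. Let $\phi:[-\infty,\infty)\to[-1/2,1/2]$ be the non-decreasing function
\begin{displaymath}
\phi(z):=\max\Big\{-\frac12,\ \min\Big\{\frac12,\frac z{4b}\Big\}\Big\},
\end{displaymath}
and put
\begin{displaymath}
\sigma:=\phi(Z),\qquad D:=\phi\big(Z+\log(1+\pi_*)\big)-\phi(Z)\ge0.
\end{displaymath}
Set $F_1=F_3:=F$, $\Theta_1=\Theta_3:=\Theta$, and
\begin{equation}
\label{eq:children}
\begin{aligned}
F_2&:=(1+\sigma)F,&\qquad\Theta_2&:=(1+\sigma)\Theta+D(F+\Theta),\\
F_4&:=(1-\sigma)F,&\Theta_4&:=(1-\sigma)\Theta.
\end{aligned}
\end{equation}
Improvements in $I_2$ increase $\sigma$, which creates the extra term in $\Theta_2$. Improvements in $I_4$ do not affect $\sigma$, so the factor $1+\sigma$ can be compensated there at no loss.

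\begin{lemma}
\label{lem:children}
The triples $(I_i,F_i,\Theta_i)$ are admissible and satisfy \eqref{eq:size}.
\end{lemma}

\begin{proof}
Both $\sigma$ and $\sigma+D$ take values in $[-1/2,1/2]$, and $F_2+\Theta_2=(1+\sigma+D)(F+\Theta)$. This gives \eqref{eq:size} and $\inf F_i>0$. For $i=1,3$, property \eqref{eq:adm} is inherited from $I$. If $\omega\to_u\omega'$ with $u\in I_4$, then $M_1$ and $M_3$ are unchanged by Lemma~\ref{lem:mono}. So $\sigma(\omega')=\sigma(\omega)$, and \eqref{eq:adm} holds for $i=4$.

If $\omega\to_u\omega'$ with $u\in I_2$, the same lemma gives
\begin{displaymath}
M_1(\omega')=M_1(\omega)\qquad\text{and}\qquad M_3(\omega')\ge(1+\pi_*(\omega))M_3(\omega).
\end{displaymath}
Hence $\sigma(\omega')\ge\sigma(\omega)+D(\omega)$, and
\begin{displaymath}
F_2(\omega')\ge\big(1+\sigma(\omega)+D(\omega)\big)\big(F(\omega)+\Theta(\omega)\big)=F_2(\omega)+\Theta_2(\omega).\qedhere
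\end{displaymath}
\end{proof}

It remains to prove \eqref{eq:amp}. Abbreviate $\Psi:=\Psi(I,F,\Theta)$ and $\Psi_i:=\Psi(I_i,F_i,\Theta_i)$. We may assume that $\Psi>0$. Let $r_i:=\max I_i$, so that $r=r_4$, and put
\begin{displaymath}
f_t:=\E_tF,\quad g_t:=\E_t\Theta,\quad h_t:=\sqrt{f_tg_t},\quad w_i:=M_i^{-\beta},\quad w:=\min_iw_i.
\end{displaymath}
By Lemma~\ref{lem:cond}, $w_i$ is $\sG_{r_i}$-measurable and $\pi_t=g_t/f_t$ almost surely. By the conditional Cauchy--Schwarz inequality, $(h_t)$ is a supermartingale. Since $\Psi=\E[wh_r]$, the formula
\begin{displaymath}
\MM(A):=\Psi^{-1}\E[wh_r\one_A]
\end{displaymath}
defines a probability measure. The term $D$ gives a substantial gain on the event
\begin{displaymath}
\sE:=\{|Z|\le b\}\cap\{\pi_*\ge\pi_r/16\}.
\end{displaymath}
The next lemma shows that, unless this event is likely under $\MM$, the intervals $I_1$ and $I_3$ already provide a gain.

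\begin{lemma}
\label{lem:13}
The number $\Delta:=(\Psi_1+\Psi_3)/\Psi-2$ is non-negative, and
\begin{displaymath}
\MM(\sE)\ge1-101\,b\Delta.
\end{displaymath}
\end{lemma}

\begin{proof}
For $i=1,3$, the supermartingale property gives
\begin{equation}
\label{eq:13}
\Psi_i=\E[w_ih_{r_i}]\ge\E[w_ih_r]\ge\Psi.
\end{equation}
Thus $\Delta\ge0$ and $\Psi_1\le(1+\Delta)\Psi$. Almost surely,
\begin{displaymath}
w_1+w_3=\min\{w_1,w_3\}\big(1+e^{\beta|Z|}\big)\ge w\,(2+\beta|Z|).
\end{displaymath}
Inserting this in \eqref{eq:13} yields $\beta\int|Z|\,\diff\MM\le\Delta$. By Markov's inequality,
\begin{equation}
\label{eq:Z}
\MM\{|Z|>b\}\le\frac{\Delta}{\beta b}=100\,b\Delta.
\end{equation}

Let $B$ be the event that $\pi_t\notin[\pi_{r_1}/4,4\pi_{r_1}]$ for some $t\in\{r_1,\dots,r\}$. Let $\tau$ be the first such $t$, with $\tau:=r$ on $B^c$. Then $\tau$ is a stopping time and $B\in\sG_\tau$. We claim that
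\begin{equation}
\label{eq:Hell}
h_{r_1}\ge\E_{r_1}\big[h_\tau\big(1+\tfrac14\one_B\big)\big].
\end{equation}
On $\{g_{r_1}=0\}$, both sides vanish almost surely. On the complementary event, put $\alpha:=\sqrt{\pi_{r_1}}$, so that $\alpha f_{r_1}=g_{r_1}/\alpha=h_{r_1}$. Optional sampling gives
\begin{displaymath}
h_{r_1}=\E_{r_1}\big[\tfrac12(\alpha f_\tau+g_\tau/\alpha)\big].
\end{displaymath}
If $h_\tau>0$, the expression in square brackets equals $h_\tau(v+v^{-1})/2$ with $v:=\sqrt{\pi_\tau}/\alpha$. It is therefore always at least $h_\tau$. On $B$ it is at least $5h_\tau/4$, because there $v\notin[1/2,2]$. This proves \eqref{eq:Hell}.

Multiply \eqref{eq:Hell} by $w_1$, take expectations, and apply optional sampling to $(h_t)$. We obtain
\begin{displaymath}
\Psi_1\ge\E\big[w_1h_\tau\big(1+\tfrac14\one_B\big)\big]\ge\E\big[w_1h_r\big(1+\tfrac14\one_B\big)\big]\ge\Psi\big(1+\tfrac14\MM(B)\big).
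\end{displaymath}
Hence $\MM(B)\le4\Delta\le b\Delta$. On $B^c$ we have $\pi_*\ge\pi_{r_1}/4\ge\pi_r/16$. Together with \eqref{eq:Z}, this proves the lemma.
\end{proof}

\begin{lemma}
\label{lem:24}
We have
\begin{displaymath}
\Psi_2+\Psi_4\ge\Big(2+\frac{\MM(\sE)}{192b}-\beta\Big)\Psi.
\end{displaymath}
\end{lemma}

\begin{proof}
Let $i\in\{2,4\}$. Since $F_i\le3F/2$, we have $\max_{t\in I_i}W_tF_i\le3M_i/2$. The process $\sqrt{\E_tF_i\,\E_t\Theta_i}$ is a supermartingale, and $w_i$ is $\sG_{r_i}$-measurable with $w_i\ge w$. Therefore
\begin{equation}
\label{eq:24}
\Psi_i\ge(2/3)^\beta\,\E\Big[w_i\sqrt{\E_{r_i}F_i\,\E_{r_i}\Theta_i}\Big]\ge(2/3)^\beta\,\E\Big[w\sqrt{\E_rF_i\,\E_r\Theta_i}\Big].
\end{equation}
Both $\sigma$ and $D$ are $\sG_r$-measurable. So the last square root equals $(1-\sigma)h_r$ for $i=4$, while
\begin{displaymath}
\E_rF_2=(1+\sigma)f_r,\qquad\E_r\Theta_2=(1+\sigma)g_r+D(1+\pi_r)f_r.
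\end{displaymath}

On $\sE$, the function $\phi$ has slope $1/(4b)$ on $[Z,Z+b]$. Using $\log(1+v)\ge v/(1+v)$, we get there
\begin{displaymath}
D\ge\frac{\min\{b,\log(1+\pi_*)\}}{4b}\ge\frac1{4b}\cdot\frac{\pi_*}{1+\pi_*}\ge\frac1{64b}\cdot\frac{\pi_r}{1+\pi_r}.
\end{displaymath}
Consequently, $\E_r\Theta_2\ge(1+\sigma+\one_\sE/(64b))g_r$. Since $\sqrt{v(v+\varepsilon)}\ge v+\varepsilon/3$ for $0\le\varepsilon\le3v$, it follows that
\begin{displaymath}
\sqrt{\E_rF_2\,\E_r\Theta_2}\ge\Big(1+\sigma+\frac{\one_\sE}{192b}\Big)h_r.
\end{displaymath}
When we add \eqref{eq:24} for $i=2$ and $i=4$, the terms containing $\sigma$ cancel, leaving
\begin{displaymath}
\Psi_2+\Psi_4\ge(2/3)^\beta\Big(2+\frac{\MM(\sE)}{192b}\Big)\Psi.
\end{displaymath}
Finally, $(2/3)^\beta\ge1-0.41\beta$, and the factor in large parentheses is at most $2.01$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
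In view of Lemma~\ref{lem:children}, only \eqref{eq:amp} is left to check. By Lemmas~\ref{lem:13} and~\ref{lem:24}, and since $\beta\le1/(400b)$,
\begin{displaymath}
\frac1\Psi\sum_{i=1}^4\Psi_i\ge4+\Delta+\frac{1-101\,b\Delta}{192b}-\beta\ge4+\frac1{192b}-\frac1{400b}\ge4+\frac1{384b}.
\end{displaymath}
It remains to divide by $4$ and to note that $1+1/(1536b)\ge e^{1/(1600b)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Fix $a\in\R$, and start with
\begin{displaymath}
I:=\{1,\dots,N\},\qquad F:=1+\one\{L\ge a+1\},\qquad\Theta:=\one\{a\le L<a+1\}.
\end{displaymath}
Since $F+\Theta=1+\one\{L\ge a\}$, this triple is admissible by (A2.1). As $\E_N$ is the identity and $W_tF\le2$,
\begin{displaymath}
\Psi(I,F,\Theta)\ge2^{-\beta}\,\Prob{a\le L<a+1}.
\end{displaymath}
Apply Theorem~\ref{thm:amp} in $J$ rounds, each time dividing every interval into four equal parts. This gives admissible triples $(\{t\},F^{(t)},\Theta^{(t)})$, $t=1,\dots,N$, with
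\begin{equation}
\label{eq:leaves}
\frac1N\sum_{t=1}^NF^{(t)}=F\le2,\qquad\Theta^{(t)}\le2(3/2)^J,
\end{equation}
and
\begin{equation}
\label{eq:lower}
\frac1N\sum_{t=1}^N\Psi\big(\{t\},F^{(t)},\Theta^{(t)}\big)\ge2^{-\beta}e^{J/(1600b)}\,\Prob{a\le L<a+1}.
\end{equation}

We bound each term on the left from above. Put $m_t:=\E F^{(t)}$. Admissibility implies $\Theta^{(t)}(\omega)\le\int F^{(t)}(\omega')\,\kappa_t(\omega,\diff\omega')$ for $\omega\in G_t$. Hence, by (A3) and \eqref{eq:leaves},
\begin{displaymath}
\E\Theta^{(t)}\le Km_t+2(3/8)^J\le K(m_t+1).
\end{displaymath}
By Lemma~\ref{lem:cond} and the inequalities of Cauchy--Schwarz and H\"older,
\begin{align*}
\Psi\big(\{t\},F^{(t)},\Theta^{(t)}\big)^2
&\le\E\Theta^{(t)}\cdot\E\big[(\E_tF^{(t)})^{1-2\beta}\mu_t^{-2\beta}\big]\\
&\le K(m_t+1)\,m_t^{1-2\beta}H^{2\beta}\le KH^{2\beta}(m_t+1)^2.
\end{align*}
By \eqref{eq:leaves}, the left-hand side of \eqref{eq:lower} is thus at most $3\sqrt KH^\beta$. Since $3\cdot2^\beta\le4$ and $a$ is arbitrary,
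\begin{displaymath}
Q(L)\le4\sqrt K\exp\left\{\frac{\log H}{100b^2}-\frac J{1600b}\right\}\qquad\text{for all }b\ge4.
\end{displaymath}
Choose $b:=32J^{-1}\log H$, which exceeds $4$ because $H\ge4^J$. The exponent becomes $-J^2/(102400\log H)$. The theorem follows, since $J=\log N/\log4$ and $102400\log^24<2\cdot10^5$.
\end{proof}

\section*{Appendix: Mean and concentration of the longest chain}

\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Let $L'_j$ be the length of the longest chain among $j$ independent uniform points in $[0,1]^d$. Bollob\'as and Winkler \cite{BW88} proved that $j^{-1/d}\E L'_j$ has a limit in $(0,\infty)$. Hence
\begin{equation}
\label{eq:binmean}
cj^{1/d}\le\E L'_j\le Cj^{1/d},\qquad j\ge1.
\end{equation}
Averaging over a Poisson number of points gives \eqref{eq:mean}.

For \eqref{eq:conc}, we use the following inequality from \cite{BLM00}. Let $X\ge0$ be a function of finitely many independent random variables. Suppose that for each $i$ there is a function $X^{(i)}$, not depending on the $i$-th variable, such that $0\le X-X^{(i)}\le1$ and $\sum_i(X-X^{(i)})\le X$. Then
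\begin{equation}
\label{eq:BLM}
\Prob{|X-\E X|>u}\le2\exp\left\{-\frac{u^2}{2\E X+2u/3}\right\},\qquad u>0.
\end{equation}

Take $j>v$ independent uniform points and retain each of them independently with probability $v/j$. Let $X$ be the length of the longest chain of retained points, and let $X^{(i)}$ be the same quantity with the $i$-th point discarded. Then $X-X^{(i)}\in\{0,1\}$, and the value $1$ occurs only for points lying on every longest chain. So \eqref{eq:BLM} applies. As $j\to\infty$, the variable $X$ converges in law to $L_v$. Its second moment is at most $v+v^2$, so $\E X\to m(v)$. Thus \eqref{eq:BLM} holds for $L_v$. Taking $u=\lambda^{2/3}$ and using $m(v)\le m(s)\le C\lambda$ yields \eqref{eq:conc}.

\end{document}
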